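# A linear degree bound for the hyperbolicity of general hypersurfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a general hypersurface of degree $d\ge 1000\max(n,2000)$ in $\mathbb P^n$ is Kobayashi hyperbolic. Here "general" refers to a nonempty Zariski-open set. The best previous bound for this statement has order $n^4$, and linear growth is optimal.

## 1. Introduction

Kobayashi conjectured that a general hypersurface of large degree $d$ in complex projective space $\mathbb P^n$ is hyperbolic. The expected threshold is about $2n$, and every hypersurface of degree $d\le 2n-3$ contains a line.

**Previous results.** Siu [Siu] and Brotbek [Brot] proved the conjecture for very large $d$. The best bound in high dimension is of order $n^4$. It is due to Bérczi and Kirwan [BK], using Riedl–Yang [RY]; Cadorel [Ca] obtained order $n^5$ with Green–Griffiths jets. For surfaces in $\mathbb P^3$, Xie and Zhao [XZ] obtained $d\ge18$, and Cui, Hou, Liu and Xie [CHLX] obtained $d\ge15$.

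Linear bounds were known only with weaker notions of genericity. Clemens, Ein and Voisin [Cl, Ei, Vo] exclude rational and elliptic curves on *very general* hypersurfaces. A recent preprint of Guo, Hou and Xie [GHX] obtains hyperbolicity of *almost every* hypersurface in the sharp range $d\ge2n-2$, for large $n$. These statements allow a Zariski-dense exceptional set.

**Theorem A.** *Let $n\ge2$ and $d\ge1000\max(n,2000)$. There is a nonempty Zariski-open set of hypersurfaces of degree $d$ in $\mathbb P^n$ all of whose members are Kobayashi hyperbolic.*

This determines the order of growth of the threshold in the Zariski-open form of Kobayashi's conjecture. In particular, in this range a general hypersurface contains no rational or elliptic curve, and the integer forms defining hyperbolic hypersurfaces have density one. We do not reach the conjectured constant $2$, and the earlier bounds remain better for small $n$. We do not use [GHX].

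**Method.** We spread jet differential equations over a Zariski-open set and prove a uniform degree bound for entire curves of finite order. As in Xie and Zhao, constructibility then upgrades Clemens' theorem from "very general" to "general". Their degree bound rests on the Lu–Miyaoka inequality for surfaces. Ours is Theorem B below.

Let $R_j$ be the space of forms of degree $j$ on $\mathbb C^{n+1}$, and put $V=R_d$. For $F\in V$, let $X=X_F$ be its zero locus and $\widehat X\subset\mathbb C^{n+1}\setminus\{0\}$ the cone over it. Write $\langle\cdot\rangle_r$ for the mean over $|z|=r$.

A holomorphic map $f:\mathbb C\to\widehat X$ is *admissible* if its components have finite order and $T(r):=\langle\log|f|\rangle_r$ satisfies $T(r)/\log r\to\infty$. An admissible map is *thick* if its image in $X$ lies in no algebraic curve of degree at most $d^n$.

**Theorem B.** *Let $n\ge2000$ and $1000n\le d\le n^2$. For general $F\in V$, there is no thick curve in $\widehat X_F$.*

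Section 3 constructs many jet differentials of order $n^2$. As in Siu's method, we then differentiate them in the universal family. Siu's slanted vector fields have pole order growing with the jet order, which would be too costly here. Our main new estimate (§§5–6) says that along a thick curve the cost is $2$ per direction, up to a controlled error. In §7, a Wronskian and the instability argument of Kempf and Ramanan–Ramanathan [Ke, RR] combine these two facts.

**Parameters.** Under the hypotheses of Theorem B, put
$$k=n^2,\qquad M=nk,\qquad m=Mb,\qquad a=nb\log n,\qquad t=\lceil200a\rceil,$$
where $b$ is an integer, sufficiently large in terms of $n$ and $d$.

## 2. Curves of bounded degree

**Lemma 1.** *There is a nonempty Zariski-open set $S\subset V$ such that, for $F\in S$, the hypersurface $X_F$ is smooth, contains no curve of degree $\le3n$, and contains no curve of degree $\le d^n$ and geometric genus $\le1$.*

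*Proof.* We argue as in [XZ, §6.2]. Integral curves of bounded degree lie in finitely many Hilbert schemes, and the geometric genus is constructible in families. So the set of excluded $F$ is constructible.

On a very general $X$, every integral curve of degree $\delta$ and geometric genus $g$ satisfies $2g-2\ge(d-2n)\delta$ [Cl, Ei]. Since also $2g-2\le\delta(\delta-3)$, a very general $F$ is not excluded. Hence the excluded set is not Zariski dense. ∎

*Theorem B implies Theorem A.* Put $n'=\lfloor d/1000\rfloor\ge n$. Restriction of forms from $\mathbb P^{n'}$ to $\mathbb P^n$ is a surjective linear map, hence Zariski open, and subvarieties of hyperbolic varieties are hyperbolic. We may therefore assume $n=n'$, so that Theorem B applies.

Take a general $F\in S$. If $X_F$ is not hyperbolic, Brody's lemma [Brod] gives a nonconstant entire curve with bounded derivative, hence of finite order. If this map is rational, precompose it with $e^z$. Hadamard factorization now gives an admissible lift. By Theorem B, the image lies in an integral curve of degree $\le d^n$. That curve has geometric genus $\le1$, contradicting Lemma 1. ∎

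From now on $F\in S$.

**Lemma 2.** *Let $W\subset X$ be the Zariski closure of the image of a thick curve. For general $\ell\in R_1$ and $1\le\sigma\le3n$, the points of $W\cap\{\ell=0\}$ impose at least $\binom{\sigma+2}2$ independent conditions on $R_j$ for every $j\ge\sigma$.*

*Proof.* It suffices to treat $j=\sigma$. Choose an integral curve $\Gamma\subset W$ of degree $>d^n$. Consider the common zero locus of all forms of degree $\le d$ vanishing on $\Gamma$, and let $\Sigma\subset X$ be a component containing $\Gamma$. Bézout's theorem gives $\deg\Sigma\le d^n$, so $\dim\Sigma\ge2$. If $\Sigma$ is a surface, its degree exceeds $3n$ by Lemma 1.

Let $\pi$ be a general projection to $\mathbb P^3$. Then $\pi(\Sigma)$ lies on no surface of degree $\le\sigma$. By the definition of $\Sigma$, neither does $\pi(\Gamma)$.

Laudal's lemma [La] states that if a general plane section of an integral space curve of degree $>\sigma^2+\sigma$ lies on a curve of degree $\sigma$, then the space curve lies on a surface of degree $\sigma$. So a general plane section of $\pi(\Gamma)$ imposes $\binom{\sigma+2}2$ conditions. The corresponding hyperplane meets $\Gamma$ transversally, and semicontinuity proves the lemma. ∎

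## 3. Many jet differentials at every point

Let $\mathcal J_F$ be the space of $k$-jets $(x,x',\dots,x^{(k)})$ of curves in $\widehat X_F$. These spaces form a smooth family $\mathcal J\to S$.

Write $F_i=\partial F/\partial x_i$. On the *chart* $F_i\ne0$, denote the coordinates other than $x_i$ by $u_1,\dots,u_n$. The $u_l^{(j)}$, $0\le j\le k$, are local coordinates on $\mathcal J_F$. Give $u_l^{(j)}$ *weight* $j$. *Scaling* means multiplying all of $x,x',\dots,x^{(k)}$ by the same constant.

Let $\mathcal E$ be the vector bundle on $X$ whose sections are the functions on $\mathcal J_F$ of weight $\le m$ that are homogeneous of degree $-t$ under scaling. Put $H_F=H^0(X,\mathcal E)$. The rank of $\mathcal E$ is $\nu(m)$, where
$$\nu(q)=\#\Big\{\alpha\in\mathbb N^{n\times k}:\sum_{l,j}j\alpha_{lj}\le q\Big\}.$$
Since $\nu(q)$ is asymptotic to a constant times $q^M$, and $(1-s/m)^M\le e^{-s/b}$ for $0\le s\le m$, for large $b$ we have
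$$\nu(m-s)\le2e^{-s/b}\nu(m)\qquad(s\ge0).\tag{1}$$

Put $\Lambda=\dim\mathcal O_{X,x}/\mathfrak m_x^b$ and $\Lambda'=h^0(\mathcal O_X(2dm))$. As $b\to\infty$, the ratio $\Lambda'/\Lambda$ tends to $d(2dM)^{n-1}$. Hence
$$\Lambda+\Lambda'\le n^{6n}\Lambda.\tag{2}$$

**Proposition 3.** *For every $x\in X$, the image of $H_F\to\mathcal E/\mathfrak m_x^b\mathcal E$ has dimension at least $\frac12\nu(m)\Lambda$.*

*Proof.* It suffices to show that $h^1(\mathfrak m_x^b\mathcal E)\le\frac12\nu(m)\Lambda$. We use the Green–Griffiths filtration and its Schur decomposition [GG, Me], with a probabilistic estimate in the spirit of [De].

Define a bundle $\mathcal Q$ of rank $n$ and determinant $\mathcal O_X(d-1)$ by
$$0\to\mathcal O_X(1-d)\xrightarrow{(F_i)}\mathcal O_X^{n+1}\to\mathcal Q\to0.$$
Then $\mathcal Q(-1)$ is the bundle of scaling-invariant $1$-forms on $\widehat X$. Modulo terms in lower derivatives, $u^{(j)}$ transforms like $du$. Thus $\mathcal E$ has a filtration with graded bundle
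$$\bigoplus_{\sum jl_j\le m}\Big(\bigotimes_{j=1}^k\operatorname{Sym}^{l_j}(\mathcal Q(-1))\Big)\otimes\mathcal O_X(-t).$$
This is a direct sum of Schur bundles $\mathcal G_\lambda=(S_\lambda\mathcal Q)(-|\lambda|-t)$ with $|\lambda|\le m$. Call $\lambda$ *good* if $|\lambda|\le16a$ and $\lambda_n\ge a/(4n)$.

*Cohomology.* A tensor product of $n$ symmetric powers of $\mathcal Q$ has a resolution whose $i$-th term, $0\le i\le n$, is a sum of copies of $\mathcal O_X(-i(d-1))$. So every $S_\lambda\mathcal Q$ is $(n+1)d$-regular in the sense of Castelnuovo–Mumford. Factoring out $(\det\mathcal Q)^{\lambda_n}$ gives
$$\operatorname{reg}\mathcal G_\lambda\le(n+1)d+|\lambda|+t-(d-1)\lambda_n.$$

For good $\lambda$ this is at most $-b$, because $(d-1)/(4n)\ge249$. Then $H^1(\mathcal G_\lambda)=0$ and $\mathcal G_\lambda(-b)$ is globally generated. Hence $H^1(\mathfrak m_x^b\mathcal G_\lambda)=0$.

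For any $\lambda$, the bundle $\mathcal G=\mathcal G_\lambda$ is $3m$-regular. For a smooth divisor $Z\in|\mathcal O_X(3m)|$, the restriction sequences give
$$h^1(\mathcal G)\le h^0(\mathcal G(3m)|_Z)\le h^0(\mathcal G(6m)|_Z)\le h^0(\mathcal G(6m)).$$
Since $\mathcal Q^*(d-1)=\bigwedge^{n-1}\mathcal Q$ is globally generated, $\mathcal Q$ embeds as a sheaf in $\mathcal O_X(d-1)^n$. So $\mathcal G(6m)$ embeds in $\mathcal O_X(2dm)^{\operatorname{rk}\mathcal G}$. By (2),
$$h^1(\mathfrak m_x^b\mathcal G)\le n^{6n}\Lambda\operatorname{rk}\mathcal G.$$
It remains to show that the summands that are not good make up at most a fraction $\frac12n^{-6n}$ of the rank.

*Counting.* By the Robinson–Schensted–Knuth correspondence, this fraction is the probability that a uniformly chosen matrix $\alpha$ of weight $\le m$ has a shape $\lambda$ that is not good.

As $b\to\infty$, the point $y_{lj}=j\alpha_{lj}/b$ becomes uniformly distributed on the simplex $y\ge0$, $\sum y_{lj}\le M$. The density there is $M!/M^M\le3\sqrt M\,e^{-\sum y_{lj}}$. At the cost of a factor $3\sqrt M$, we may therefore treat the $y_{lj}$ as independent exponential variables of mean $1$.

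We have $|\lambda|/b=\sum y_{lj}/j$ and
$$\mathbf E\,e^{|\lambda|/(2b)}=\prod_{j\le k}\Big(1-\frac1{2j}\Big)^{-n}\le(2\sqrt k)^n.$$
So $|\lambda|>16a$ has probability at most $2^nn^{-7n}$.

By Greene's theorem [Gr], $\lambda_1+\dots+\lambda_{n-1}$ is the largest sum of entries of $\alpha$ over a union of $n-1$ chains in the product order on $[n]\times[k]$. Fix a maximizing union. Scan one cell in each column from left to right, starting in row $n$, and decrease the row index after each scanned cell that belongs to the union.

The scanned cells in the union form an antichain, so there are at most $n-1$ of them. The other scanned entries have sum at most $\lambda_n$. There are at most $(k+1)^n$ possible patterns.

For a fixed pattern, put $c=n^{3/2}$. By the exponential Markov inequality, the probability that this sum is less than $a/(4n)=\frac14b\log n$ is at most
$$n^{c/4}\prod_{j=n}^k(1+c/j)^{-1}\le n^{c/4}\exp\Big(-\sum_{j=n}^k\frac c{j+c}\Big)\le n^{-c/4}.$$
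Here we used $(k+c)/(n+c)=\sqrt n$. Finally, for $n\ge2000$,
$$3\sqrt M\,\big(2^nn^{-7n}+(k+1)^nn^{-c/4}\big)<\tfrac14n^{-6n}.\qquad∎$$

**Lemma 4.** *Fix a chart. Let $\tau$ be a product of vector fields, the $i$-th being a constant linear combination of the $\partial/\partial u_l^{(j)}$ with $j\ge o_i\ge1$. Then*
$$\dim\tau H_F\le2n^{6n}e^{-\sum o_i/b}\,\nu(m)\Lambda.$$

*Proof.* Say the chart is $F_0\ne0$. Differentiating $F(x)=0$ shows that $F_0^{2j}x_0^{(j)}$ is a polynomial in $x$ and the derivatives of $u$. So for $P\in H_F$, the coefficients of $F_0^{2m}P$, as a polynomial in $u',\dots,u^{(k)}$, are regular on all of $\widehat X$.

The same holds for $F_0^{2m}\tau P$, which has weight at most $m-\sum o_i$. Each of its coefficients is a section of some $\mathcal O_X(q)$, where $q\le2dm$ does not depend on $P$. Thus $\dim\tau H_F\le\nu(m-\sum o_i)\Lambda'$. Apply (1) and (2). ∎

## 4. Degrees along an entire curve

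In §§4–6, fix a thick curve $f$, numbered so that $f_0\not\equiv0$. Choose radii $r_i\to\infty$ with $\sum1/T(r_i)<\infty$. Write $\operatorname{Lim}u$ for the limit of $u(r_i)/T(r_i)$ along a fixed nonprincipal ultrafilter.

Call a function $\rho\ge0$ *small* if $\langle\log^+\rho\rangle_r=O(\log r)$. Sums and products of small functions are small. By the logarithmic derivative lemma, $|g^{(j)}/g|$ is small for every nonzero meromorphic $g$ of finite order. In particular, $|f^{(j)}|/|f|$ is small.

Let $K$ be the field of meromorphic functions with Nevanlinna characteristic $O(T(r))$. It is stable under $\partial=d/dz$ and contains every $f_i^{(j)}/f_0$.

A *bundle* will be a holomorphic vector bundle on $\mathbb C$, with a Hermitian metric off a discrete set and a $K$-structure on its meromorphic sections. Let $O(q)$ be the trivial line bundle with norm $|s|\,|f|^{-q}$ and $K$-structure $Kf_0^q$. A finite-dimensional Hermitian space gives a *constant* bundle.

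We identify a $K$-subspace with the saturated subbundle it spans, and give subbundles and quotients their induced metrics. Apart from one modification in §5, all our bundles arise from the $O(q)$ by sums, tensor operations, subbundles and quotients.

For a nonzero $K$-section $s$ of $\det E$, put
$$\deg E=\operatorname{Lim}\big(N(r,\operatorname{div}s)-\langle\log\|s\|\rangle_r\big),$$
where $N(r,\cdot)$ is the counting function. By Jensen's formula this is finite and independent of $s$. It is additive in exact sequences, and $\deg O(q)=q$. The *slope* is the degree divided by the rank.

A *morphism* is a $K$-linear map that is holomorphic and has small norm. We need three facts.

**(D1)** *If a morphism $E\to E'$ is bijective over $K$, then $\deg E\le\deg E'$.*

Indeed, its determinant has no poles and has small norm. Using coordinate projections, we see that subbundles of a constant bundle, or of a sum of copies of $O(-1)$, have degree $\le0$.

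**(D2)** *Let $E$ be a direct sum of bundles $O(q)$, and let $D$ be $\partial$ plus a bounded $K$-linear map. For a subspace $A\subset E$, put $A_i=A+DA+\dots+D^iA$ and $A_{-1}=0$. The $K$-linear surjection $A\to A_i/A_{i-1}$ induced by $D^i$ has small norm.*

This map is a composite of the maps $A_l/A_{l-1}\to A_{l+1}/A_l$. So it suffices to bound $\partial:B\to E/B$ for any subspace $B$. At each $z$, write $B$ as a graph using its Plücker coordinate of largest norm. There are finitely many choices. The entries $g$ of the graph have norm $\le1$ at $z$, so their derivatives have norm at most $|g'/g|$. This proves (D2).

**(D3)** *If the slopes of subspaces of $E$ are bounded above, then $E$ has a Harder–Narasimhan filtration.*

The argument is standard (cf. [CM]). By (D1),
$$\deg(A+B)+\deg(A\cap B)\ge\deg A+\deg B.$$
Let $s$ be the supremum of the slopes, and take the largest rank in which $s$ is approached. Two subspaces of that rank with slopes sufficiently close to $s$ must coincide, since their sum also has slope close to $s$. So $s$ is attained, and we continue with the quotient.

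Write $E^{\ge y}$ for the step of the filtration with slopes $\ge y$. It is the largest subspace all of whose nonzero quotients have slope $\ge y$. We have
$$\int_2^\infty\operatorname{rk}E^{\ge y}\,dy=\deg E^{\ge2}-2\operatorname{rk}E^{\ge2}\ \ge\ \deg E-2\operatorname{rk}E.\tag{3}$$

## 5. A height inequality

Let $e(z)\in V^*$ be evaluation at $f(z)$. The vectors $e,e',\dots,e^{(\kappa-1)}$ span a subbundle defined over $K$. We show that any subbundle of small rank containing it is very negative.

**Proposition 5.** *Let $1\le\kappa\le2k+2$ and $\sigma=\lfloor\sqrt{2\kappa}\rfloor$. If a subbundle $E$ of the constant bundle $V^*$ contains $e,e',\dots,e^{(\kappa-1)}$, then*
$$\deg E\le-(d-\sigma+1)\kappa+2\operatorname{rk}E.$$

*Proof.* **Step 1: a generic hyperplane.** Let $K_0\subset K$ be a countable differential field over which $E$ is defined. Choose a point $z_*$ at which no nonzero element of $K_0$ has a zero or a pole. Let $k_0\subset\mathbb C$ be the countable field of values at $z_*$. Let $W$ be as in Lemma 2.

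Almost every $\ell\in R_1$ has the following properties.

1. The conclusion of Lemma 2 holds, and the coefficients of $\ell$ are algebraically independent over $k_0$.
2. The zeros of $\ell\circ f$ are simple, and their counting function has $\operatorname{Lim}$ equal to $1$.
3. Suppose a polynomial $g(x,\ell)$ over $k_0$, homogeneous in $x$, vanishes at $(f(v),\ell)$ for one zero $v$ of $\ell\circ f$. Then $g(\cdot,\ell)$ vanishes on $W\cap\{\ell=0\}$.

In property 2, simplicity follows from Sard's theorem. The proximity function of $f$ to $\ell$ is nonnegative and has bounded mean over unit vectors $\ell$. Since $\sum1/T(r_i)<\infty$, it is $o(T(r_i))$ for almost every $\ell$. The First Main Theorem gives the claim.

For property 3, consider the connected manifold $\{(z,\ell):\ell(f(z))=0\}$, of dimension $n+1$. Its image is Zariski dense in $\{(x,\ell)\in W\times R_1:\ell(x)=0\}$. A polynomial not vanishing on this variety cuts out a proper analytic subset of the manifold, whose projection to $R_1$ has measure zero. There are only countably many polynomials over $k_0$.

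Fix such an $\ell$, and let $L\subset K$ be the differential field generated by $K_0$ and the coefficients of $\ell$. Evaluation at $z_*$ shows that $L\cap\mathbb C\subset k_0(\ell)$.

**Step 2: a modified constant bundle.** Fix $j\ge\sigma$ and put $\bar R_j=R_j/\ell R_{j-1}$. Each zero $v$ of $\ell\circ f$ gives a nonzero constant vector $e_v\in\bar R_j^*$, namely evaluation at $f(v)$.

Let $G_q$ be the bundle obtained from the constant bundle $\bar R_j^*$ by adjoining the local section $(z-v)^{-q}e_v$ at every such $v$. Keep the constant metric. Then $\deg G_q=q$ by property 2, and $\partial$ maps holomorphic sections of $G_q$ to holomorphic sections of $G_{q+1}$. Quotients of $G_q$ have degree $\ge0$ by (D1), so its subbundles have degree $\le q$.

We claim that
$$\deg A\le2\operatorname{rk}A\quad\text{for every subspace }A\subset G_\kappa\text{ defined over }L.\tag{4}$$
Suppose not, and take a counterexample $A$ of least rank. Then every nonzero quotient of $A$ defined over $L$ has slope $>2$.

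Regard $A_i=A+\partial A+\dots+\partial^iA$, for $0\le i\le\kappa$, as subbundles of $G_{2\kappa}$. The maps $\partial^i:A\to A_i/A_{i-1}$ are holomorphic and defined over $L$. They have small norm by (D2). Applying (D1) and summing over $i$ gives
$$2\operatorname{rk}A_\kappa<\deg A_\kappa\le2\kappa.$$
So $\operatorname{rk}A_\kappa<\kappa$, and the chain has stabilized. Thus $A_\kappa$ is stable under $\partial$, and its reduced row echelon basis is constant. That is, $A_\kappa=C\otimes K$ for a complex subspace $C\subset\bar R_j^*\subset R_j^*$ defined over $k_0(\ell)$, with $\dim C<\kappa$.

If $C$ contained no $e_v$, the modification would not affect it, and $A_\kappa$ would have degree $0$. So $C$ contains some $e_v$. Apply property 3 to the forms annihilated by $C$, after clearing denominators. It follows that $C$ contains the evaluations at all points of $W\cap\{\ell=0\}$. Lemma 2 gives $\dim C\ge\binom{\sigma+2}2>\kappa$, a contradiction. This proves (4).

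**Step 3: filtering by powers of $\ell$.** Let $U=E^\perp\subset V$, so that $\deg U=\deg E$. Put $U_j=U\cap\ell^{d-j}R_j$. The map $\ell^{d-j}g\mapsto g\bmod\ell$ embeds $U_j/U_{j-1}$ in $\bar R_j$. Let $q_j$ be the codimension of its image. Then $\sum_{j=0}^dq_j=\operatorname{rk}E$, and $\deg(U_j/U_{j-1})\le0$ for all $j$.

Let $j\ge\sigma$, and let $\ell^{d-j}g(z;\cdot)$ be a holomorphic section of $U_j$ near a zero $v$. It is annihilated by $e,\dots,e^{(\kappa-1)}$. Hence
$$(\zeta-z)^\kappa\quad\text{divides}\quad\ell(f(\zeta))^{d-j}\,g(z;f(\zeta))$$
as functions of $(z,\zeta)$ near $(v,v)$. Since $\ell(f(\zeta))$ is coprime to $\zeta-z$, the power $(\zeta-z)^\kappa$ divides $g(z;f(\zeta))$. Setting $\zeta=v$ gives $e_v(g(z;\cdot))=O((z-v)^\kappa)$.

Thus $U_j/U_{j-1}\to G_\kappa^*$ is a morphism. The annihilator $A\subset G_\kappa$ of its image has rank $q_j$ and is defined over $L$. By (D1) and (4),
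$$\deg(U_j/U_{j-1})\le\deg G_\kappa^*+\deg A\le-\kappa+2q_j.$$
Summing over $j$ proves the proposition. ∎

## 6. The cotangent bundle of the universal jet space

Let $\Omega_j$ be the cotangent bundle of the total space of the family of $j$-jet spaces over $S$, pulled back along $z\mapsto(f(z),\dots,f^{(j)}(z),F)$. To describe it, put
$$\widetilde\Omega_j=O(-1)^{(n+1)(j+1)}\oplus V^*,$$
where the first summand has the frame $dx_i^{(l)}$, $l\le j$. Let $D$ be $\partial$ plus the shift that sends $dx_i^{(l)}$ to $dx_i^{(l+1)}$ and kills $V^*$. With $\eta=\sum F_i(f)\,dx_i+e$, we have
$$\Omega_j=\widetilde\Omega_j/\operatorname{span}(\eta,D\eta,\dots,D^j\eta).$$
Each $D^l\eta$ is a morphism from $O(-d)$. So the subbundle of relations has degree at least $-(j+1)d$.

On the region where $|F_i(f)|$ is the largest of the partial derivatives, it is comparable to $|f|^{d-1}$, since $X$ is smooth. There the chart $F_i\ne0$ gives an identification
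$$O(-1)^{n(j+1)}\oplus V^*\simeq\Omega_j.\tag{5}$$
Solving the relations for the $dx_i^{(l)}$ shows that this map and its inverse have small norm on that region.

Consequently
$$V^*=:\Omega_{-1}\subset\Omega_0\subset\Omega_1\subset\cdots,$$
and the degree of a subspace does not depend on the $\Omega_j$ in which it is computed. The *order* of an element is the least $j$ such that it lies in $\Omega_j$. For $j\ge0$, the operator $D$ induces an isomorphism $\Omega_j/\Omega_{j-1}\to\Omega_{j+1}/\Omega_j$.

**Proposition 6.** *Let $1\le J\le k+1$, and let $A\subset\Omega_{J-1}$ satisfy $A\cap V^*=0$. If the nonzero elements of $A$ have $p$ distinct orders, then*
$$\deg A\le2\operatorname{rk}A+6p\sqrt J.$$

*Proof.* Put $\kappa=2J$ and $\Omega=\Omega_{\kappa-1}$. Let $B\subset\Omega$ be any subspace and $\widetilde B\subset\widetilde\Omega_{\kappa-1}$ its preimage. Then $\deg B\le\deg\widetilde B+\kappa d$.

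The projection $\widetilde B\to V^*$ has kernel of degree $\le0$. Its image contains $e,\dots,e^{(\kappa-1)}$ and has rank at most $\operatorname{rk}B+\kappa$. Proposition 5 gives
$$\deg B\le2\operatorname{rk}B+(\sigma+1)\kappa\le2\operatorname{rk}B+6J^{3/2}.$$
So (D3) applies to $\Omega$ and to $A$, and by (3),
$$\int_2^\infty\operatorname{rk}\Omega^{\ge y}\,dy\le6J^{3/2}.\tag{6}$$

Now put $B_y=\sum_{i=0}^JD^i(A^{\ge y})\subset\Omega$. Apply (D2) to the preimage of $A^{\ge y}$ in $\widetilde\Omega_{J-1}$. Each successive quotient of the partial sums defining $B_y$ receives a morphism from $A^{\ge y}$ that is surjective over $K$. Hence all nonzero quotients of $B_y$ have slope $\ge y$, and $B_y\subset\Omega^{\ge y}$.

We may assume $p\ge1$. For some $j\ge0$, the space $A^{\ge y}$ contains at least $(\operatorname{rk}A^{\ge y})/p$ elements of order $j$ that are independent modulo $\Omega_{j-1}$. Their images under $D^0,\dots,D^J$ are independent. Therefore
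$$\operatorname{rk}A^{\ge y}\le\frac pJ\operatorname{rk}\Omega^{\ge y}.$$
Integrate over $y\ge2$ and use (3) and (6). ∎

## 7. Proof of Theorem B

Suppose that the set of $F\in S$ admitting a thick curve is Zariski dense.

### Step 1. A minimal family

A *trap* consists of an irreducible variety $\Theta$ dominating $S$ and a reduced, closed, scaling-invariant subset $\mathcal Y\subset\mathcal J\times_S\Theta$ with the following property. For a Zariski-dense set of $\theta$, the fibre $Y_\theta$ contains the jet lift $j_kf(\mathbb C)$ of some thick curve $f$.

By assumption, $\mathcal J$ is a trap. Choose a trap whose general fibre has least dimension. After a generically finite base change, passage to a component, and shrinking $\Theta$, we may assume:

**(a)** The map $\Theta\to S$ is smooth, and the $Y_\theta$ are irreducible.

**(b)** The spaces $H_F$, and their subspaces of sections vanishing to order $\ge\mu$ along $Y_\theta$, form vector bundles over $\Theta$. (Only finitely many orders $\mu$ occur.)

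After shrinking again, minimality gives two more properties.

**(c)** No thick jet lift lies in the locus where $\mathcal Y\to\Theta$ is not smooth.

**(d)** For every $\theta$ and every nonzero $P\in H_F$, no thick jet lift lies in
$$\{\xi\in Y_\theta:\operatorname{mult}_\xi P>\operatorname{ord}_{Y_\theta}P\}.$$

Indeed, the sets in (c) and (d) are proper, closed and scaling-invariant in $Y_\theta$. They form finitely many algebraic families, parametrized by $\theta$ or by the pairs $(\theta,P)$ of a given order. Suppose they contained thick jet lifts for a dense set of $\theta$. Then a component of the closure of the corresponding parameters would carry a trap of smaller fibre dimension.

Fix $\theta$, its image $F$, and a thick curve $f$ whose jet lift lies in $Y=Y_\theta$. We apply §§4–6 to $f$.

### Step 2. Leading forms

Choose a locally closed $S'\subset\Theta$ through $\theta$ that is étale over $S$. By (c), the conormal spaces of $\mathcal Y|_{S'}$ along the curve define a subbundle
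$$\mathcal N\subset\Omega_k\qquad\text{with}\qquad\mathcal N\cap V^*=0.$$
It is defined over $K$ because $\mathcal Y$ is scaling-invariant. At general $z$, it restricts isomorphically to the conormal space of $Y$ in $\mathcal J_F$.

Let $P\in H_F$ have order $\mu$ along $Y$. By (b), it extends over a neighbourhood of $\theta$ in $S'$ with order $\ge\mu$ along every fibre of $\mathcal Y$. The extension has multiplicity $\ge\mu$ in the total space wherever $\mathcal Y|_{S'}\to S'$ is smooth. By continuity, this holds along the whole curve.

Its Taylor term of degree $\mu$ is therefore a holomorphic section $\phi_P$ of $\operatorname{Sym}^\mu\mathcal N$. This is the leading form of $P$ along $Y$, restricted to the curve. It is nonzero by (d).

In the frames (5), the coefficients of $\phi_P$ are partial derivatives of the extension. A coefficient involving $q$ derivatives in the variables $u_l^{(j)}$ is homogeneous of degree $-t-q$. It is a polynomial in $u',\dots,u^{(k)}$ with coefficients regular on the chart. Compactness of the region in $X$ where $|F_i|$ is largest bounds it by $|f|^{-t-q}$ times a small function. So $\phi_P$ is a morphism
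$$O(t)\to\operatorname{Sym}^\mu\mathcal N.$$

### Step 3. A Wronskian

By Proposition 3, choose $H\subset H_F$ of dimension $h\ge\frac12\nu(m)\Lambda$ that injects into $\mathcal E/\mathfrak m_x^b\mathcal E$ at $x=[f(0)]$. The same then holds at $x=[f(z)]$ for all $z$ outside a discrete set.

Filter $H$ by the order along $Y$. The map $P\mapsto\phi_P$ identifies its $\mu$-th graded piece with a complex vector space $H_\mu$ of sections of $\operatorname{Sym}^\mu\mathcal N$.

Let $L_{\mu i}(z)\subset\operatorname{Sym}^\mu\mathcal N_z$ consist of the $i$-th derivatives at $z$ of those sections in $H_\mu$ that vanish there to order $\ge i$. Its dimension $r_{\mu i}$ is constant off a discrete set, and $\sum r_{\mu i}=h$.

Take a basis $\phi_1,\dots,\phi_q$ of $H_\mu$, and let $i_1\le\dots\le i_q$ list each $i$ exactly $r_{\mu i}$ times. Differentiating in the frames (5), form
$$\Phi_\mu=\sum_{\pi\in\mathfrak S_q}\operatorname{sgn}(\pi)\,\phi_{\pi(1)}^{(i_1)}\otimes\dots\otimes\phi_{\pi(q)}^{(i_q)}.$$

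At a general $z$, make a constant unimodular change of basis so that $\phi_l$ vanishes to order $i_l$. Only permutations preserving the $i_l$ contribute. Thus $\Phi_\mu(z)$ is independent of the chart and spans $\bigotimes_i\det L_{\mu i}(z)$.

It follows that $\Phi_\mu$ is holomorphic everywhere. By the logarithmic derivative lemma, differentiation increases norms by at most a small factor. Hence $\Phi=\bigotimes_\mu\Phi_\mu$ is a nonzero morphism from $O(th)$ to a tensor power of $\mathcal N$.

Given a $K$-basis $w=(w_1,\dots,w_c)$ of $\mathcal N$, expand $\Phi$ in that basis. Let $\Pi(w)\subset\mathbb R_{\ge0}^c$ be $1/h$ times the convex hull of the multidegrees that occur.

### Step 4. Bounds for the polytope

Suppose that $w$ is adapted to the filtration $\mathcal N\cap\Omega_j$, and let $o_i$ be the order of $w_i$. We claim that every $\gamma\in\Pi(w)$ satisfies
$$\sum_i\gamma_i\le5a,\tag{7}$$
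$$\sum_{i\in I}o_i\gamma_i\le2b|I|+13a\qquad\text{for every }I\subset\{1,\dots,c\}.\tag{8}$$

It suffices to treat a vertex $\gamma$. Fix a general $z_0$, put $\xi=j_kf(z_0)$, and choose a chart containing $\xi$. Take a generic linear functional whose minimum on $\Pi(w)$ is at $\gamma$. The *initial exponent* of a polynomial in the $w_i(z_0)$ is the exponent minimizing this functional.

Gaussian elimination in the spaces $L_{\mu i}(z_0)$ gives a basis of $H$ with pairwise distinct triples $(\mu,i,\alpha)$. Here $\mu$ is the order of $P$ along $Y$, the integer $i$ is the order of $\phi_P$ at $z_0$, and $\alpha$ is the initial exponent of $\phi_P^{(i)}(z_0)$. For the uniform probability on this basis, we have $\gamma=\mathbf E\alpha$.

*Proof of (7).* We have $\sum\gamma_i=\mathbf E\mu$. Restrict to a slice through $\xi$ obtained by fixing one nonzero coordinate $u_l$. The other $n-1$ coordinates, centred at $f(z_0)$, are local coordinates $y$ on $X$. Centre the variables $u',\dots,u^{(k)}$ at $\xi$ as well. This preserves the space of polynomials of weight $\le m$.

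Truncation modulo $(y)^b$ embeds $H$ in the span of $\nu(m)\Lambda$ monomials. Sections of order $\ge s$ along $Y$ land in the span of the monomials of total degree $\ge s$. Summing dimensions over $s\ge1$ shows that $\mathbf E\mu$ is at most twice the mean total degree of these monomials.

By the limiting distribution in §3, this mean is at most $b+nb(2\log n+1)$ for large $b$. This gives (7).

*Proof of (8).* We may assume $o_i\ge1$ for all $i\in I$. Since $w$ is adapted and $z_0$ is general, for each $i\in I$ there is a constant vector field $\tau_i$ such that:

- $\tau_i$ involves only the $\partial/\partial u_l^{(j)}$ with $j\ge o_i$;
- $w_{i'}(\tau_i)=\delta_{ii'}$ at $z_0$ for all $i'$.

Let $\beta\in\mathbb N^I$, and let $P$ be a basis element with triple $(\mu,i,\alpha)$ and $\alpha\ge\beta$ coordinatewise. Differentiation acts on leading forms by contraction. So $\tau^\beta P$ has triple $(\mu-|\beta|,i,\alpha-\beta)$. These triples are distinct, so the corresponding functions $\tau^\beta P$ are linearly independent. Lemma 4 gives
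$$\Pr(\alpha\ge\beta)\le4n^{6n}\exp\Big(-\sum_{i\in I}o_i\beta_i/b\Big).$$
By rounding up, this also holds for real $\beta\ge0$.

Write $e^{y/2}=1+\int_0^y\frac12e^{s/2}\,ds$ for each $y=o_i\alpha_i/b$, and expand the product over $i\in I$. Integrating the tail bound gives
$$\mathbf E\exp\Big(\sum_{i\in I}\frac{o_i\alpha_i}{2b}\Big)\le4n^{6n}2^{|I|}.$$
Jensen's inequality now gives (8).

Add (7) and (8), taking $I=\{i:(o_i+1)\gamma_i>2b\}$. We obtain
$$\sum_i\big((o_i+1)\gamma_i-2b\big)^+\le18a.\tag{9}$$

### Step 5. The instability filtration

Only finitely many polytopes $\Pi(w)$ occur as $w$ ranges over all $K$-bases. Choose $w$ maximizing the distance from $0$ to $\Pi(w)$. Let $\gamma$ be the point of $\Pi(w)$ nearest to $0$; it is rational. Define
$$\mathcal N_{>s}=\operatorname{span}(w_i:\gamma_i>s),$$
and let $\operatorname{gr}_s$ be the graded piece of this filtration at level $s$.

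The condition that $\Pi(w)$ lie in the half-space $\{x:x\cdot\gamma\ge|\gamma|^2\}$ depends only on this weighted filtration. So for any other basis $w'$ adapted to it, with matching numbering, $\Pi(w')$ lies in the same half-space. By maximality, $\Pi(w')$ contains a point of norm $\le|\gamma|$. That point must be $\gamma$. Thus
$$\gamma\in\Pi(w')\quad\text{for every adapted basis }w'.\tag{10}$$

We claim that
$$t\le\sum_ss\deg\operatorname{gr}_s=\int_0^\infty\deg\mathcal N_{>s}\,ds.\tag{11}$$

Let $\bar\Phi$ be the image of $\Phi$ in the graded piece of level $h|\gamma|^2$ of the induced tensor filtration. It is again a morphism from $O(th)$. Choose $q\ge1$ clearing the denominators of $\gamma$. Let the group $\prod_s\mathrm{GL}(\operatorname{gr}_s)$ act on $\bar\Phi^{\otimes q}$, with the action twisted by $\prod_s\det_s^{-qhs}$.

By (10), the weight polytope of this vector contains $0$ for every choice of $K$-bases of the $\operatorname{gr}_s$. So no one-parameter subgroup defined over $K$ sends it to $0$.

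Kempf's theorem [Ke] states that, for a reductive group over a perfect field, a rational vector whose orbit closure contains $0$ is sent to $0$ by a rational one-parameter subgroup. Hence some homogeneous invariant polynomial of degree $q'>0$ does not vanish on our vector. We may take it to have rational coefficients.

Evaluating this invariant gives a nonzero map, independent of bases,
$$O(qq'th)\longrightarrow\bigotimes_s(\det\operatorname{gr}_s)^{qq'hs}.$$
Computing in holomorphic frames shows that it is holomorphic. Computing in orthonormal frames shows that it has small norm. Now (D1) gives (11). If $\mathcal N=0$, then $\Phi$ is itself a nonzero morphism $O(t h)\to O(0)$, and (11) holds as well.

### Step 6. The contradiction

Any two filtrations of a vector space have a common adapted basis. By (10), we may therefore assume that $w$ is also adapted to the order filtration. Then $\gamma$ satisfies (7) and (9).

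For $s>0$, put
$$Z(s)=\sum_{i:\ 2b/(o_i+1)<s<\gamma_i}(o_i+1).$$
By (9), $\int_0^\infty Z(s)\,ds\le18a$.

Suppose $\mathcal N_{>s}\ne0$, and let $J-1$ be the largest order occurring in it. Among the distinct orders $o$ that occur, say $p_0$ satisfy $o+1\le2b/s$ and $p_1$ do not. Then
$$p_0\le\min(k+1,\lfloor2b/s\rfloor),\qquad p_1^2\le2Z(s).$$
If $p_1>0$, we also have $J\le Z(s)$. Proposition 6 therefore gives
$$\deg\mathcal N_{>s}\le2\operatorname{rk}\mathcal N_{>s}+6\Big(\sqrt{k+1}\,\min(k+1,\lfloor2b/s\rfloor)+\sqrt2\,Z(s)\Big).$$

We integrate over $s$. By (7), $\int\operatorname{rk}\mathcal N_{>s}\,ds=\sum\gamma_i\le5a$. Also, for $n\ge2000$,
$$\sqrt{k+1}\int_0^\infty\min(k+1,\lfloor2b/s\rfloor)\,ds=2b\sqrt{k+1}\sum_{j=1}^{k+1}\frac1j\le4.5\,a.$$
Thus (11) yields
$$200a\le t\le10a+6\big(4.5+18\sqrt2\big)a<190a.$$
This contradiction proves Theorem B, and hence Theorem A. ∎
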